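\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2.5cm, bottom=2.5cm, left=3cm, right=3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}

\title{Infinitely many knots for which every slope is characterizing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that infinitely many knots in $S^3$ are determined by each one of their Dehn surgeries. The examples are the twisted Whitehead doubles of knots with two sufficiently complicated prime summands. The main step applies to any surgery, integral or not, on any knot: if the surgered manifold is irreducible and contains two disjoint, sufficiently complicated pieces bounded by incompressible tori, then the dual knot can be isotoped off one of them.
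\end{abstract}
\maketitle

\section{Introduction}
A slope $p/q\in\Q$ is \emph{characterizing} for a knot $K\subseteq S^3$ if $S^3_{p/q}(K')\cong S^3_{p/q}(K)$ forces $K'=K$. Every slope is characterizing for the unknot, by Kronheimer, Mrowka, Ozsv\'ath and Szab\'o \cite{KMOS}, and for the trefoils and the figure-eight knot, by Ozsv\'ath and Szab\'o \cite{OS}. We know of no other knot with this property in the literature. A good deal is understood about non-integer slopes. Lackenby proved that every knot has characterizing slopes \cite{La}, McCoy that almost all slopes with $q\geq3$ are characterizing for any given knot \cite{Mc2}, and Sorya that all non-integer slopes are characterizing for composite knots \cite{So}. Explicit ranges have been found for $5_2$ \cite{BS}, for the $(-2,3,7)$-pretzel knot \cite{Mc1} and for various Whitehead doubles \cite{Wa}. Integer slopes are harder. Baker and Motegi showed that a knot need not have any characterizing integer slope \cite{BM}, and the case of negative integers is singled out as a difficulty in \cite{Mc1}. Recently Merz and Santoro proved that $0$ is characterizing for most twisted Whitehead doubles \cite{MS}. The purpose of this article is to give an infinite family of knots for which all slopes are characterizing.

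Call a compact orientable $3$-manifold $W$ \emph{thick} if its interior is hyperbolic of finite volume with one cusp, $\pi_1(W)$ has rank at least $1000$, and every essential surface in $W$ has $\chi\leq-1000$. A knot is thick if its exterior is. We write $D_\pm(J,t)$ for the $t$-twisted Whitehead double of $J$ with positive or negative clasp.

\begin{thm}\label{thm:main}
Let $J$ be a knot with at least two thick prime summands. Then every slope is characterizing for $D_\pm(J,t)$, for all $t\in\Z$.
\end{thm}

The other summands of $J$ are arbitrary, and the two thick ones may be equal. We construct infinitely many thick knots $J_1$ in Section~\ref{sec:examples}. The slice knots $D_+(J_1\#-J_1,0)$ then give the following.

\begin{cor}\label{cor:main}
There are infinitely many knots, and even infinitely many smoothly slice knots, for which every slope is characterizing.
\end{cor}

All our examples are satellites, and we do not know whether infinitely many hyperbolic knots have this property. We have not tried to optimize the constant $1000$.

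\subsection*{Locating the dual knot}
If $Y$ is obtained by surgery on a knot $K'$, the core of the surgery solid torus is the \emph{dual knot}. For non-integer surgeries there are strong bounds on how the dual knot meets tori and Heegaard surfaces \cite{GL2,BGL1}. For integer surgeries such bounds can fail \cite{BGL2}. The key input to Theorem~\ref{thm:main} is a substitute that holds for all slopes.

\begin{thm}\label{thm:dual}
Let $Y$ be an irreducible manifold obtained by non-trivial surgery on a knot in $S^3$. Let $W_1,W_2\subseteq Y$ be disjoint thick submanifolds whose boundaries are incompressible in $Y$. Then the dual knot can be isotoped off $W_1$ or off $W_2$.
\end{thm}

In particular, an irreducible surgery on a hyperbolic knot never contains two such pieces. This is related to Motegi's question of whether the number of JSJ pieces in such a surgery is bounded (see \cite{ET}).

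We do not bound the number of points in which the dual knot meets a torus. Instead we enclose it in a submanifold $V$ with boundary of bounded genus, and we reduce the number of disks in which $V$ meets the torus. A theorem of Gordon and Luecke \cite{GL} shows that adding one well-chosen $1$-handle to $V$ removes a tenth of these disks. A theorem of Gabai \cite{Ga2} shows that the genus can be brought back below a universal bound while multiplying the number of disks by at most $33$. Alternating the two moves removes all the disks. Thickness guarantees that $V$ never swallows $W_i$ on the way, much as for the tangles of Robertson and Seymour \cite{RS}. The deduction of Theorem~\ref{thm:main} uses Gabai's theorem in the manner of Ni \cite{Ni} and of Merz and Santoro \cite{MS}.

\subsection*{Conventions}
\begin{itemize}
\item Slopes $p/q$ are in lowest terms with $q\geq1$, and $\cong$ denotes orientation-preserving homeomorphism.
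\item Surfaces are orientable unless we say otherwise. An \emph{essential} surface is connected, properly embedded, incompressible and not boundary parallel. We write $\chi_-(S)$ for the sum of $\max\{0,-\chi\}$ over the components of $S$.
\item $K'$ is a knot in $S^3$ with exterior $X$ and meridian $\mu$, and $\sigma\neq\mu$ is a slope. The manifold $Y=X(\sigma)$ is irreducible and contains an incompressible torus. The dual knot is $\kappa\subseteq Y$.
\item If $U\subseteq X$ is a compact submanifold containing a collar of $\partial X$, then $\partial_1U=\partial U\setminus\partial X$, and $U(\mu)\subseteq S^3$ and $U(\sigma)\subseteq Y$ are its fillings.
\item Surfaces in $X$ meet transversely, and their boundaries meet minimally on $\partial X$. An arc in a surface is \emph{trivial} if it is parallel in that surface into $\partial X$.
\end{itemize}

\section{Preliminaries}

\subsection{Planar surfaces}
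A \emph{punctured disk of slope $\alpha$} is a connected planar surface in $X$ with one \emph{outer} boundary curve in the interior of $X$ and at least one further boundary curve. The further curves, called \emph{punctures}, lie on $\partial X$ and have slope $\alpha$.

\begin{lem}\label{lem:GL}
Let $B$ be a punctured disk of slope $\sigma$. Let $A$ be a punctured disk, or a properly embedded connected planar surface, of slope $\mu$. If each of $A,B$ misses the outer boundary of the other, then some arc of $A\cap B$ is trivial in $A$ or in $B$.
\end{lem}
\begin{proof}
Gordon and Luecke proved that if $X$ contains properly embedded planar surfaces of slopes $\mu$ and $\sigma$, and no arc of intersection is trivial in either, then $X(\sigma)$ has a lens space summand \cite[Proposition~2]{GL}. Replace each punctured disk by two parallel copies joined by an annulus along the outer boundary. The new surfaces are planar and properly embedded, and copies of non-trivial arcs are non-trivial in them. Since $Y$ has no lens space summand, the lemma follows.
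\end{proof}

\begin{lem}\label{lem:arcs}
Let $A,B\subseteq U$ be surfaces meeting $\partial X$ in curves of different slopes. Suppose that $B$ is connected, $\pi_1$-injective in $U$, and not an annulus with boundary in $\partial X$. Then no arc of $A\cap B$ is trivial in $A$.
\end{lem}
\begin{proof}
Such an arc has both ends on one component of $\partial A$. By the parity rule, it joins two components of $\partial B$ that are oppositely oriented on $\partial X$. The frontier of a neighbourhood of the arc and these two curves is essential in $B$. It is null-homotopic in $U$, because the arc is homotopic into $\partial X$.
\end{proof}

We obtain a variant of a theorem of Scharlemann \cite{Sc1}.

\begin{cor}\label{cor:disjoint}
Let $x,y\subseteq\partial_1U$ be disjoint curves bounding disks in $U(\mu)$ and $U(\sigma)$, respectively. Then $x$ or $y$ bounds a disk in $U$.
\end{cor}
\begin{proof}
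Otherwise, disks with the fewest punctures are incompressible punctured disks, and Lemmas~\ref{lem:GL} and~\ref{lem:arcs} contradict each other.
\end{proof}

\subsection{The Thurston norm}
\begin{thm}[{\cite[Corollary~2.4]{Ga2}}]\label{thm:Gabai}
Let $M$ be a Haken manifold whose boundary is a union of tori. Let $S$ be an incompressible norm-minimizing surface, non-zero in $H_2(M,\partial M)$ and disjoint from a component $P$ of $\partial M$. Then $S$ remains incompressible and norm-minimizing in all but at most one Dehn filling along $P$.
\end{thm}

A cohomology class vanishing on $\partial X$ can be evaluated on any arc with ends in $\partial X$, by closing the arc up in $\partial X$.

\begin{lem}\label{lem:cohomology}
Let $H\subseteq X$ be compact and connected and contain a collar of $\partial X$. Let $A,B\subseteq H$ be properly embedded, $\pi_1$-injective punctured disks of slopes $\mu,\sigma$. Suppose that their outer boundaries lie in the interior of a connected subsurface $S\subseteq\partial_1H$ with non-empty boundary. If $\xi\in H^1(H;\Z)$ vanishes on $\partial X$ and on $S$, then $\xi$ vanishes on every arc of $A\cap B$ with both ends in $\partial X$.
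\end{lem}
\begin{proof}
Let $N$ be the double of $H$ along $\partial_1H\setminus\operatorname{int}S$. The pull-back of $\xi$ under the folding map $N\to H$ vanishes on $\partial N$. So it is dual to a closed norm-minimizing surface whose components are spheres or incompressible. It suffices to show that each non-separating component $\Sigma$ has algebraic intersection zero with the arcs in question.

Let $M$ be the double of $N$ along the double of $S$. Its boundary consists of four tori, one of which is $\partial X$. We claim that $\Sigma$ is $\pi_1$-injective in $M(\mu)$ or in $M(\sigma)$. We may assume that $\Sigma$ is not a sphere. Since $M$ retracts onto $N$ and the singular norm equals the Thurston norm \cite[Corollary~6.18]{Ga1}, $\Sigma$ is $\pi_1$-injective and norm-minimizing in $M$. Cut $M$ along a complete system of spheres disjoint from $\Sigma$ and cap off. If $\Sigma$ and $\partial X$ lie in different pieces the claim is clear, and otherwise it follows from Theorem~\ref{thm:Gabai}.

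Suppose that $\Sigma$ is $\pi_1$-injective in $M(\sigma)$. Each circle of $\Sigma\cap B$ is null-homotopic in $M(\sigma)$, and therefore in $\Sigma$, in $N$, in $H$ and finally in $B$. So every arc in $B$ with ends on $\partial X$ has algebraic intersection zero with $\Sigma$. In the other case the same argument applies to $A$.
\end{proof}

\subsection{Bridge spheres}\label{sec:bridge}
We fix a planar surface $Q\subseteq X$ of slope $\mu$. If $X$ contains an essential one, we choose it. Otherwise thin position for $K'$ is bridge position, by Thompson's theorem \cite{Th}, and we let $Q$ be the corresponding punctured bridge sphere. It has at least four punctures, since $K'$ is non-trivial.

In the second case, an essential curve in $Q$ is \emph{upper} or \emph{lower} if it bounds a disk in $X$ above or below $Q$. An arc joining different punctures is upper or lower if it is a bridge arc on that side. Thinness implies that every upper arc meets every lower arc (see \cite[Section~4]{Ga3}). Each side of an upper curve contains an upper arc, and likewise for lower curves. So every upper curve meets every lower curve. We need Scharlemann's no nesting lemma \cite{Sc2} in this setting.

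\begin{lem}\label{lem:nesting}
If an essential curve $c$ in the bridge sphere $Q$ bounds an embedded disk $\Delta\subseteq X$ transverse to $Q$, then $c$ is upper or lower.
\end{lem}
\begin{proof}
We induct on the number of circles in $Q\cap\operatorname{int}\Delta$. Those that are inessential in $Q$ can be removed. By induction the others are upper or lower. Being disjoint, they all have the same type, say upper. Let $\Pi$ be the piece of $\Delta$ adjacent to $c$, which we may assume is not a disk. If $\Pi$ lies above $Q$, then $c$ is upper by Dehn's lemma. Otherwise, attach to the lower side of $Q$ upper disks for the other boundary curves of $\Pi$. Then $c$ bounds a disk in the resulting manifold. If $c$ were essential in the compressed surface, then \cite[Lemma~1.1]{CG} would give disjoint upper and lower curves. So $c$ bounds a disk in the compressed surface, and is upper.
\end{proof}

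\subsection{Thick submanifolds}\label{sec:thick}
Let $W\subseteq Y$ be thick, with boundary $T$ incompressible in $Y$, and let $M$ be the closure of $Y\setminus W$. For a compact connected submanifold $V\subseteq Y$, let $\Gamma(V)$ be the image of $\pi_1(V)$ in $\pi_1(Y)$. We call $V$ \emph{small} if $\Gamma(V)$ contains no conjugate of $\pi_1(W)$. The following consequence of work of Weidmann is derived in the appendix.

\begin{lem}\label{lem:rank}
If $\pi_1(Y)$ is generated by $\pi_1(M)$ and $r$ elements, then $\pi_1(W)$ has rank at most $3r+2$.
\end{lem}

\begin{lem}\label{lem:barrier}
Suppose that $V$ is small and $\chi_-(\partial V)\leq368$. Then $\pi_1(Y)$ is not generated by $\pi_1(M)$, $\Gamma(V)$ and two further elements. In particular, if $\Gamma(V')$ is generated by $\Gamma(V)$ and one element, then $V'$ is small.
\end{lem}
\begin{proof}
We show that if $V$ is small and $\chi_-(\partial V)\leq2n\leq368$, then $\Gamma(V)$ is generated by $n+1$ subgroups, each cyclic or conjugate into $\pi_1(M)$. We induct on the sum of the squares of the genera of the components of $\partial V$, and then on their number.

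A sphere in $\partial V$ bounds a ball. Either the ball contains $V$, or it can be added to $V$ without changing $\Gamma(V)$. Adding a $2$-handle to $V$ does not change $\Gamma(V)$ either. Suppose that $\partial V$ compresses into $V$, and cut along the disk. If the compressed component is a torus we get a sphere, so either $\Gamma(V)$ is cyclic or it is unchanged. Otherwise $\chi_-$ drops by two. Then $\Gamma(V)$ is generated by the groups of the two resulting pieces, or by the group of the single piece and one element. The pieces are small, so induction applies.

There remains the case that $\partial V$ is incompressible. Since $W$ is thick, $\partial V$ can be isotoped off $W$. As $V$ is small it does not contain $W$, so it lies in $M$.

Thus $\Gamma(V)$ lies in a subgroup generated by $\pi_1(M)$ and $185$ elements. The first assertion follows from Lemma~\ref{lem:rank}, because $3\cdot187+2<1000$. For the second, use the conjugating element as the other further generator.
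\end{proof}

\section{Proof of Theorem~\ref{thm:dual}}
We keep the notation of Section~\ref{sec:thick}. Most of the work goes into the following statement about a single thick submanifold.

\begin{prop}\label{prop:closed}
Suppose that $T$ meets the surgery solid torus in a non-empty set of meridian disks and that $F=T\cap X$ is incompressible in $X$. Then the interior of $W\cap X$ contains a closed connected surface $S$ of positive genus which is incompressible in $X$ and has $\chi_-(S)\leq368$.
\end{prop}

A \emph{system} $\cQ$ is a finite union of disjoint parallel copies of an isotope of $Q$, called \emph{levels}, such that no circle of $\cQ\cap F$ bounds a disk in $\cQ$. Since $F$ is incompressible, the last condition can always be arranged by an isotopy supported in balls that miss the arcs of $\cQ\cap F$. We call these arcs \emph{edges}. By Lemma~\ref{lem:arcs}, no edge is trivial in its level. A level is \emph{good} if none of its edges is trivial in $F$. The \emph{faces} are the disks among the regions into which the edges cut $\cQ$ and $F$. Faces in $\cQ$ contain no circles of $\cQ\cap F$, so different faces have disjoint interiors. The \emph{sides} of a face are the edges in its boundary, counted with multiplicity.

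For a set $E$ of edges, let $V(E)\subseteq X$ be a thin regular neighbourhood of the union of $\partial X$, the edges in $E$, and the faces all of whose sides are in $E$. Put
\[c(E)=\chi_-(\partial_1V(E)),\qquad \Gamma(E)=\Gamma(V(E)(\sigma)),\]
and call $E$ small if $V(E)(\sigma)$ is small. Adding an edge to $E$ adds a $1$-handle and some $2$-handles to $V(E)$. This raises $c$ by at most two and adds one generator to $\Gamma$. By Lemma~\ref{lem:barrier}, it preserves smallness as long as $c(E)\leq368$.

We say that $E$ is \emph{saturated} if no face has exactly one side outside $E$. Adding such a side adds a cancelled $1$-handle and perhaps further $2$-handles. So passing to the smallest saturated set containing $E$ does not increase $c$ or change $\Gamma$. We write $E+e$ for the saturation of $E\cup\{e\}$. A saturated set is \emph{closed} if $c(E+e)>c(E)$ for all $e\notin E$. By adding edges one at a time, any small $E$ with $c(E)\leq368$ can be enlarged to a closed small set without increasing $c$.

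Let $E$ be saturated, and let $\Sigma$ be $F$ or a level. The \emph{pieces} of $\Sigma$ are the components of $\Sigma\cap V(E)$ that meet $\partial X$. For $\Sigma=F$ these are all the components. A \emph{disk piece} is a piece that is a punctured disk. Let $\Sigma^E$ be the closure of the complement of the pieces. By an outermost arc argument, $\Sigma^E$ has no disk components, and each edge of $\Sigma$ outside $E$ meets $\Sigma^E$ in an essential arc. We group these edges into \emph{classes} by parallelism in $\Sigma^E$. Each class has two ends, and the \emph{valence} of a disk piece is the number of such ends on its outer boundary. Adding one edge of a class and saturating adds the whole class. Our aim is to make
\[d(E)=\text{the number of disk pieces of }F\]
equal to zero. When $E$ is enlarged, each new disk piece contains an old one, so $d$ does not increase.

Suppose that a level has $n$ disk pieces and is not itself a piece. Then $n\geq2$, and the complement of its pieces has $\chi\geq2-n$. The components of this complement other than annuli therefore contain at most $3(n-2)$ classes, and each annulus contains at most one. Hence
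\begin{equation}\label{eq:valence}
\text{some disk piece has valence at most $5$, and more than half have valence at most $11$.}
\end{equation}

\begin{claim}\label{cl:annuli}
Let $E$ be closed. Let $\Lambda$ be an annulus or M\"obius band, properly embedded in the closure of $X\setminus V(E)$, which is a union of rectangles between parallel edges. Then $\Lambda$ is an annulus, and both its boundary curves bound disks in $\partial_1V(E)$.
\end{claim}
\begin{proof}
Let $e$ be an edge meeting $\Lambda$. All the edges meeting $\Lambda$ lie in $E+e$. So $V(E+e)$ is obtained from $V(E)\cup N(\Lambda)$ by adding $2$-handles and cancelling pairs, and adding $N(\Lambda)$ must increase $\chi_-$. This operation cuts $\partial_1V(E)$ along $\partial\Lambda$ and reglues it, which preserves $\chi$. The number of sphere components must therefore increase. A new sphere contains two disks cut off by $\partial\Lambda$. A single curve cuts off two disks only if it lies on a sphere, and that sphere is then lost. So $\partial\Lambda$ consists of two inessential curves.
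\end{proof}

The curves of $F\cap\partial_1V(E)$ are essential in $F$, and hence in $X$. So if $E$ is closed, no annulus component of $F^E$ meets an edge. Since $\chi(F^E)\geq-d(E)$, it follows that
\begin{equation}\label{eq:classes}
\text{$F$ has at most $3d(E)$ classes, and some disk piece of $F$ has valence at most $6$ if $d(E)>0$.}
\end{equation}

The first of our two moves enlarges $E$.

\begin{claim}\label{cl:grow}
Suppose that $E$ is saturated and $d(E)>0$. Then every good level has an edge outside $E$. If $E$ is closed, then each good level has an edge $e$ with $d(E+e)\leq\frac9{10}d(E)$.
\end{claim}
\begin{proof}
Let $A$ be a disk piece of the level with valence at most $5$, or the whole level if that is a piece. By Lemma~\ref{lem:GL}, for every disk piece $B$ of $F$ there is an edge outside $E$ with an endpoint in $A\cap B$. This proves the first assertion. It also shows that one class of the level has endpoints on at least $d(E)/5$ disk pieces of $F$. Call these pieces \emph{touched}, and let $e$ belong to this class.

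Suppose that a disk piece $B_1$ for $E+e$ contains only one disk piece $B$ for $E$. Then the other pieces in $B_1$ are nested around $B$. If $B$ were touched, then $B_1$ would contain an edge outside $E$ that ends on $B$. This edge would either cross an annulus component of $F^E$ or be inessential in $F^E$, and neither is possible. So each new disk piece contains an untouched old one or at least two old ones. Hence $d(E+e)\leq d(E)-d(E)/10$.
\end{proof}

A piece of a level is \emph{clean} if it contains no upper or lower curve. If $Q$ is essential, all pieces count as clean. By Lemma~\ref{lem:nesting}, a clean piece contains no curve that is essential in its level and bounds a disk in $X$ transverse to the level. In particular, a clean disk piece is $\pi_1$-injective in $V(E)$. The second move shrinks $E$ to such a piece.

\begin{claim}\label{cl:shrink}
Let $E$ be closed and small, with $d(E)>0$. Suppose that some level has a clean disk piece $A$ of valence at most $11$. Then there is a system with one level and a saturated small set $E'$ of its edges such that
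\[c(E')\leq264\quad\text{and}\quad d(E')\leq33\,d(E).\]
\end{claim}
\begin{proof}
Write $V=V(E)$. By \eqref{eq:classes}, there is a disk piece $B$ of $F$ with valence at most $6$. Let $x,y\subseteq\partial_1V$ be the outer boundaries of $A$ and $B$.

\smallskip\noindent\emph{Making $x$ short.}
By Claim~\ref{cl:annuli}, $A$ is not adjacent to an annulus crossed by an edge. Fix a class in the level with an end on $x$, and a class in $F$. Two edges that are consecutive among those belonging to both classes cobound a rectangle in each surface, and the two rectangles form a surface $\Lambda$ as in Claim~\ref{cl:annuli}. So the points of $x\cap F$ that come from a given end on $x$ and a given class in $F$ lie on a single curve of $F\cap\partial_1V$. Moreover, any two of them are joined by homotopic arcs of $x$ and of that curve. Such a set of points contributes at most one to the geometric intersection number on $\partial_1V$. Therefore
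\[i(x,F\cap\partial_1V)\leq11\cdot3d(E)\quad\text{and}\quad i(x,y)\leq66.\]

Discard the other levels. Remove innermost bigons between $x$ and $F\cap\partial_1V$ by an isotopy of the remaining level supported near $\partial_1V$. Then remove the circles that bound disks in this level, to get a new system. We continue to write $A$ and $x$ for their images. Initially $A\cap F$ consists of edges and of \emph{stubs}, by which we mean arcs from $\partial X$ to $x$. Each bigon move joins two stubs to form an edge. So $A\cap F$ still consists of edges and stubs, and the edges cut $A$ into faces and a collar of $x$. There are now at most $33d(E)$ stubs, and $s=|x\cap y|\leq66$. None of these edges is trivial in $F$. Indeed, the disk it cut off would lie in $V$, contradicting Lemma~\ref{lem:arcs}.

Let $E'$ be the saturation of the set of edges in $A$. Since $A\subseteq V$, we have $\Gamma(E')\subseteq\Gamma(E)$, so $E'$ is small. Apply Lemma~\ref{lem:GL} to a disk piece of $F$ for $E'$ and a thin neighbourhood, in $A$, of the punctures, edges and faces of $A$. It shows that each such disk piece contains the endpoint of a stub. Hence $d(E')\leq33d(E)$.

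\smallskip\noindent\emph{Bounding the genus.}
Consider the graph in $B$ whose vertices are the punctures and whose edges are the edges in $A\cap B$. Every component of this graph meets a stub of $A\cap B$. For a component without stubs can only enclose other such components, and a neighbourhood of an innermost one, together with its faces, would contradict Lemma~\ref{lem:GL}. The same holds for the corresponding graph in $A$. It follows that $s\geq1$, that the graph in $A$ has at most $s$ components, and that $A\cap B$ cuts $B$ into disks, of which at most $s$ meet $y$.

Let $H$ be a regular neighbourhood of $\partial X\cup A\cup B$ in $V$, and let $S=H\cap\partial_1V$. This is a neighbourhood of $x\cup y$, so $b_1(S)=s+1$. Choose at most $s-1$ arcs in $A$ that make the graph in $A$ connected. Suppose that $\xi\in H^1(H;\Z)$ vanishes on $\partial X$, on $S$ and on these arcs. By Lemma~\ref{lem:cohomology}, it vanishes on the edges in $A\cap B$. As $A$ is planar, $\xi$ then vanishes on $\partial X\cup A$. Up to homotopy, $H$ is obtained from $\partial X\cup A\cup y$ by attaching $2$-cells, so $\xi=0$. Thus
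\[b_1(H)\leq2+(s+1)+(s-1)=2s+2.\]

Let $C$ be the union of $\partial X$, $A$ and those disks of $B$ that miss $y$. Up to homotopy, $H$ is obtained from $C$ by attaching $s$ arcs and at most $s$ disks, so $b_1(C)\leq b_1(H)$. Saturation ensures that $V(E')$ contains these disks of $B$. After shrinking the collar of $x$ we have $C\subseteq V(E')$, and $\pi_1(C)\to\pi_1(V(E'))$ is onto. So $\partial V(E')$ has total genus at most $2s+2$. As one component is the torus $\partial X$, we get $c(E')\leq4s\leq264$.
\end{proof}

To find clean pieces, we enlarge a one-level system to a \emph{sweepout}. If $Q$ is essential we add nothing, and the single level is good. If $Q$ is a bridge sphere, take a product region $Q\times[0,1]$ that contains the given level and whose ends are close to spines of the two sides. Make the height function Morse on $F$, with distinct critical values. Take as levels the two ends and one level between each pair of consecutive critical values, including the given one. As in \cite[Lemma~4.4]{Ga3}, the following hold.
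\begin{itemize}
\item The lowest level has an edge that is a lower arc, and the highest has one that is an upper arc.
\item Edges of consecutive levels project to arcs of $Q$ that can be made disjoint.
\item With at most two exceptions in each, the edges of consecutive levels are paired off. Paired edges project to isotopic arcs and are the two sides of a face in $F$.
\end{itemize}
These properties survive the removal of circles bounding disks in $\cQ$. If a set of edges of the original level is saturated in the larger system, then $c$ and $d$ do not increase and $\Gamma$ is unchanged.

\begin{claim}\label{cl:level}
For any saturated set of edges in a sweepout, some good level has at most four pieces that are not clean.
\end{claim}
\begin{proof}
We may assume that $Q$ is a bridge sphere. In a level that is not good, consider an edge that is trivial and outermost in $F$. The frontier of a neighbourhood of this edge and its two punctures bounds a disk in $X$. By Lemma~\ref{lem:nesting} the edge is an upper or lower arc. Upper and lower arcs cannot occur as edges of equal or consecutive levels. So there is a non-empty run of good levels, preceded by a level with a lower edge and followed by one with an upper edge.

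Suppose that each level in the run has at least five unclean pieces. These pieces are disjoint, so in any one level they all have the same type, upper or lower. Of two paired edges, both or neither lie in $E$, and the exceptional edges involve at most four punctures. Hence at least one unclean piece persists, up to isotopy, to each adjacent level. The type is therefore constant along the run.

In the level preceding the run, the lower edge is trivial in $F$, so it lies in $E$. Its piece contains a lower curve. This is not the piece that persists from the run, whose edges are non-trivial. So the type is lower. The same argument at the other end shows that the type is upper, which is absurd.
\end{proof}

\begin{claim}\label{cl:zero}
Some system has a saturated small set $E$ with $c(E)\leq368$ and $d(E)=0$.
\end{claim}
\begin{proof}
Consider all saturated small sets with $c\leq264$ in one-level systems. The saturation of the empty set is one, as its group is cyclic. Choose such a set with $d=d_0$ minimal, and suppose that the claim is false.

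Enlarge the system to a sweepout and the set to a closed one. Apply Claim~\ref{cl:grow} $34$ times, passing to a closed set after each application. This gives a closed small set $E$ with
\[c(E)\leq264+68=332\quad\text{and}\quad0<d(E)\leq(9/10)^{34}d_0<d_0/33.\]
Take the good level provided by Claim~\ref{cl:level}. By Claim~\ref{cl:shrink} and the minimality of $d_0$, it has no clean disk piece of valence at most $11$. By \eqref{eq:valence} it has at most seven disk pieces, and so at most $15$ classes outside annuli. By Claim~\ref{cl:annuli}, an annulus crossed by an edge joins two unclean pieces. As the level is planar, there are at most three such annuli.

So we can add all the edges of this level by adding at most $18$ edges and saturating. The result is small and has $c\leq332+36=368$. It has $d=0$ by the first assertion of Claim~\ref{cl:grow}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
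Let $V=V(E)(\sigma)$, with $E$ as in Claim~\ref{cl:zero}. No component of $T\cap V$ or of $T\setminus\operatorname{int}V$ is a disk, so the components of the latter are essential annuli in $T$. Add neighbourhoods of them to $V$ one at a time. Each adds one generator to $\Gamma(V)$. As in Claim~\ref{cl:annuli}, none increases $\chi_-(\partial V)$. So we may assume that $T\subseteq\operatorname{int}V$, with $V$ still small. By Lemma~\ref{lem:barrier}, the manifold $U=V\cup M$ satisfies
\[M\cup N(\kappa)\subseteq\operatorname{int}U,\qquad\chi_-(\partial U)\leq368,\qquad\Gamma(U)\neq\pi_1(Y).\]

The set $M\cup N(\kappa)$ is connected. So these properties persist if we compress $\partial U$ along a disk in $W\cap X$ and keep the component containing $M$. They also persist if we fill a boundary sphere with the ball it bounds in $W\cap X$. After finitely many steps, $\partial U$ has no sphere components and is incompressible in $W\cap X$, hence in $X$. It is non-empty because $\Gamma(U)\neq\pi_1(Y)$. Let $S$ be any component.
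\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Isotope $\kappa$ to meet $\partial W_1\cup\partial W_2$ minimally. If it misses one of these tori, then it misses $W_1$ or $W_2$. So suppose that it meets both. By minimality and the irreducibility of $Y$, the two punctured tori are incompressible in $X$. Proposition~\ref{prop:closed} gives closed surfaces $S_i\subseteq W_i\cap X$ that are incompressible in $X$. Each $S_i$ bounds a submanifold $Z_i\subseteq W_i\cap X$. Let $U$ be the closure of $X\setminus(Z_1\cup Z_2)$.

By minimality, $S_i$ is not parallel to $\partial W_i$. Since $W_i$ is thick, $S_i$ compresses in $W_i$, necessarily outside $Z_i$. Thus both $S_1$ and $S_2$ compress in $U(\sigma)$. The surface $S_1\cup S_2$ compresses in $S^3$, so one component, say $S_1$, compresses in $U(\mu)$. We now have disjoint curves on $S_1$ and $S_2$ which bound disks in $U(\mu)$ and $U(\sigma)$, respectively, and which are essential in $X$. This contradicts Corollary~\ref{cor:disjoint}.
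\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Throughout this section $K=D_\pm(J,t)$ and $r=p/q$. We begin by describing $Y=S^3_r(K)$.

Let $\Sigma$ be a once-punctured torus, and let $a,\gamma\subseteq\Sigma$ be curves meeting once. The exterior of the Whitehead pattern is the mapping torus of the Dehn twist $\tau_a^{\pm1}$ with a copy of $\gamma$ removed from one fibre. The surface slope of $\gamma$ is the meridian of $K$, and $m=\partial\Sigma$ is the meridian of the companion solid torus. (This comes from the fact that $0$-surgery on the Borromean rings is the $3$-torus.) Let $M_r$ be the result of $r$-surgery on the pattern. We also write $\gamma$ for the dual knot.

If $q=1$, then $M_r$ is a $\Sigma$-bundle with $\gamma$ on a fibre. Its monodromy $\varphi$ satisfies $\gamma\cdot\varphi(\gamma)=\pm1$, and $\varphi=\tau_a^{\pm1}$ when $r=0$. If $q\geq2$, then $M_r$ is hyperbolic \cite{MP}. In either case $M_r$ is irreducible, has incompressible boundary, and contains no essential annulus of slope $m$.

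Cutting $M_r$ along $\Sigma$ gives a manifold $P$ with $\partial P=\Sigma_+\cup\cA\cup\Sigma_-$, where $\cA$ is an annulus. We have $P=\Theta\cup(\Pi\times I)$, where $\Pi$ is a pair of pants and $\Theta$ is a solid torus with core $\gamma$. The two are glued along annuli $\cA_1,\cA_2$ that wind $q$ times around $\Theta$. If $q=1$, we identify $P$ with $\Sigma\times I$. Write $P[m]$ for $P$ with a $2$-handle attached along $m$. This is a cable space of order $q$, whose regular fibres on the boundary are the copies $\gamma^\pm\subseteq\Sigma_\pm$ of $\gamma$. It is $T^2\times I$ if $q=1$.

Let $J=J_1\#\cdots\#J_k$ be the prime decomposition, with $J_1$ and $J_2$ thick. Then
\[Y=M_r\cup C\cup E(J_1)\cup\dots\cup E(J_k),\]
where $E(J_i)$ is the exterior of $J_i$ and $C$ is a composing space with fibre $m$. So $Y$ is irreducible and all these tori are incompressible.

Suppose that $Y\cong S^3_r(K')$, with dual knot $\kappa$. For a submanifold $Z\subseteq Y$ containing $\kappa$, write $Z'$ for the corresponding submanifold of $S^3$. By Theorem~\ref{thm:dual} we may assume that $\kappa$ misses $E(J_1)$. Let $N$ be the closure of $Y\setminus E(J_1)$, and put $J_0=J_2\#\cdots\#J_k$. Then $N'$ is a solid torus, and its meridian is $m$ because knots are determined by their complements \cite{GL}. Since $m$ is also null-homologous in $N$, the knot $K'$ has winding number zero in $N'$ \cite[Lemma~3.3]{Go}.

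\begin{claim}\label{cl:surface}
After applying an orientation-preserving homeomorphism of $Y$, we may assume that $\kappa$ misses a surface $R\subseteq N$ consisting of $\Sigma$ and a vertical annulus in $C$.
\end{claim}
\begin{proof}
The exterior of $\kappa$ in $N$ is irreducible. Choose a norm-minimizing surface in it with boundary $m$, and let $R$ be the component with boundary. It is not a disk, so it compresses in $N'$. By Theorem~\ref{thm:Gabai}, the surface remains norm-minimizing in $N$. If $r\neq0$, only one class in $H_2(N,\partial N)$ has boundary $m$. If $r=0$, such classes differ by multiples of the torus $a\times S^1\subseteq M_0$, and twists along this torus permute them transitively. So $R$ has genus one, and we may assume that it is homologous to $\Sigma$ together with a vertical annulus.

Isotope $R$ to meet $\partial C$ minimally. Its pieces in $C$ are vertical annuli, so all its pieces have boundary slope $m$. None of the others is an annulus, so there is only one other, and it has $\chi=-1$. This piece has an odd number of boundary components, so it lies in $M_r$. If it were a pair of pants, it would cap off to a non-separating sphere in $M_r(m)$. But $M_r(m)$ is irreducible, being obtained from $P[m]$ by gluing its boundary tori. So the piece is a once-punctured torus, and it remains to isotope it to $\Sigma$.

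For $q=1$ this holds because it is incompressible and homologous to a fibre. For $q\geq2$, it is joined to $\Sigma$ by a sequence of such surfaces, each disjoint from the next \cite{PS}. It therefore suffices to consider one that lies in $P$ with boundary on $\cA$. We can make it meet a product disk separating $\cA_1$ from $\cA_2$ in $\Pi\times I$, with both vertical sides on $\cA$, in a single arc. Cutting along this disk leaves an incompressible annulus in a solid torus. This annulus is boundary parallel, so the surface is parallel to $\Sigma_+$ or $\Sigma_-$.
\end{proof}

Cutting $N$ along $R$ gives $N_0=P\cup_{\cA}E(J_0)$, where $\cA$ is glued to a meridional annulus. Let $X_0$ be the exterior of $\kappa$ in $N_0$. Compressing $R$ in $N'$ gives a meridian disk that can be pushed off $R$. Cutting $N'$ along this disk leaves a ball, which $R$ divides into two parts $U_\pm$. Thus $N_0'=U_+\natural U_-$, and $U_+,U_-$ are the two sides of a torus in $S^3$.

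\begin{claim}\label{cl:solid}
There is a non-separating curve $c\subseteq\Sigma$, equal to $\gamma$ if $q\geq2$, such that $U_\pm$ is a solid torus with meridian $c^\pm\subseteq\Sigma_\pm$. Moreover, $c^+-c^-$ vanishes in $H_1(X_0;\Q)$.
\end{claim}
\begin{proof}
Attaching a $2$-handle along a meridian turns $E(J_0)$ into a ball. So $N_0[m]\cong P[m]$, while $N_0'[m]=U_+\#U_-$. Fill the $+$ boundary torus along a slope $\alpha$, chosen at distance one from $\gamma^+$ if $q\geq2$. This turns $N_0[m]$ into a solid torus in which $\kappa$ has a surgery yielding $U_+(\alpha)\#U_-$. Different slopes $\alpha$ give different meridians, so $\kappa$ lies in a ball for at most one $\alpha$.

Scharlemann proved that a reducible surgery on a knot in a solid torus, not contained in a ball, is a surgery along a cabling slope \cite{Sc1}. Such a surgery has distance one and produces a lens space summand. So for all but one $\alpha$, either $U_+(\alpha)=S^3$, or $q=1$ and $H_1(U_+(\alpha))\neq0$. If $q=1$, we let $\alpha$ range over the slopes at distance one from the longitude of $U_+$. In both cases $U_+$ has infinitely many $S^3$ fillings, so it is a solid torus \cite{GL}. If $q\geq2$, its meridian is at distance one from infinitely many of our slopes $\alpha$, so it is $\gamma^+$. The same applies to $U_-$.

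The kernel of $H_1(\partial X_0;\Q)\to H_1(X_0;\Q)$ has dimension three, so it meets the four-dimensional subspace $H_1(\partial N_0;\Q)$ non-trivially. A non-zero class in the intersection dies in $N_0'$, so it is a combination of the two meridians. It also dies in $N_0$, and $H_1(\Sigma_\pm;\Q)\to H_1(N_0;\Q)$ are isomorphisms. So the two meridians are copies of one curve $c$, and the class is a multiple of $c^+-c^-$.
\end{proof}

\begin{claim}\label{cl:annulus}
We can isotope $\kappa$ in $N_0$ off the annulus $c\times I$ if $q=1$, and off $\cA_1$ or $\cA_2$ if $q\geq2$.
\end{claim}
\begin{proof}
Glue the two copies of $R$ in $\partial N_0$ by the identity. This turns $N_0$ into a manifold $N^*$ with torus boundary, and $X_0$ into an irreducible manifold $X^*$. By Claim~\ref{cl:solid}, some $z\in H_2(X^*)$ meets $R$ in a non-zero multiple of $[c]$. Since $H_2(N_0)=0$, the image of $z$ in $N^*$ is a multiple of the torus $c\times S^1$. The other filling of $X^*$ is $(S^1\times S^2)\#(S^1\times D^2)$. So $z$ has norm zero in both fillings. By Theorem~\ref{thm:Gabai}, it is represented by incompressible tori in $X^*$.

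Isotope these tori so that $R$ cuts them into incompressible annuli. An annulus with both ends on $\Sigma_+$ contributes zero to $H_1(\Sigma_+)$. So one of the annuli runs from $c^+$ to $c^-$. Its core is not homotopic to $m$, so it can be isotoped off $\cA$ in $N_0$, and hence into $P$. If $q=1$, it is then isotopic to $c\times I$. If $q\geq2$, it can be isotoped into $\Theta$, because distinct boundary curves of $\Pi$ are not homotopic. It is then parallel to $\cA_1$ or $\cA_2$.
\end{proof}

\begin{claim}\label{cl:core}
If $q\geq2$, then $\kappa$ is isotopic to $\gamma$. If $q=1$, then $\kappa$ is isotopic to the curve $c$ on a fibre, and $\mu$ is its surface slope.
\end{claim}
\begin{proof}
If $q=1$, redefine $\Theta$ to be a neighbourhood of $c\times I$. Cut $N_0$ along the annulus of Claim~\ref{cl:annulus}, to get
\[N_1=\Theta\cup(\Pi\times I)\cup E(J_0)\cong\Theta\,\natural\,E(J_0).\]
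The core of the annulus gives two curves $c_1\subseteq\partial\Theta$ and $c_2\subseteq\partial\Pi\times I$. The boundary connected sum is along a product disk $\Delta\subseteq\Pi\times I$ that misses $c_1$. The annulus compresses in $N_0'$, so $c_1$ or $c_2$ bounds a disk in $N_1'$. If $q=1$, then $\Theta$ can be placed on either side, so we may assume that $c_1$ does.

Suppose that $q\geq2$ and $c_2$ bounds a disk in $N_1'$. Compressing the annulus along this disk gives two meridian disks of the handlebody $N_0'$, with boundaries $c^\pm$. They cut it into a ball, and $N_1'[c_1]$ is this ball with a $1$-handle attached. So $K'$ lies in a solid torus, where it has a surgery of distance $q$ yielding $N_1[c_1]$. The latter is the connected sum of $E(J_0)$ and a lens space of order $q$. By Scharlemann's theorem quoted above, $K'$ lies in a ball in this solid torus. This is impossible, because $E(J_0)$ has incompressible boundary.

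So $c_1$ bounds a disk in $N_1'$. It does not bound one in $N_1$. By Corollary~\ref{cor:disjoint}, $\partial\Delta$ bounds a disk in $N_1$ that misses $\kappa$. Since $N_1$ is irreducible, $\kappa$ can be isotoped off $\Delta$. As $c_1$ compresses after the surgery, $\kappa$ lies in $\Theta$, and $\Theta'$ is a solid torus with meridian $c_1$. The knot $\kappa$ does not lie in a ball, because $X$ is irreducible. So by Gabai's theorem on solid torus surgeries \cite{Ga4}, it is a $0$- or $1$-bridge braid in $\Theta$, of some winding number $w\geq1$. The meridians of $\Theta$ and $\Theta'$ are then at distance $qw^2$ \cite[Lemma~3.3]{Go}. But $c_1$ winds $q$ times around $\Theta$. Hence $w=1$, and $\kappa$ is the core of $\Theta$.
\end{proof}

By \cite{GL}, it now suffices to find an orientation-preserving homeomorphism of $Y$ taking $\gamma$ to $\kappa$. For $q\geq2$ this is Claim~\ref{cl:core}, so let $q=1$. The solid tori $U_\pm$ form a Heegaard splitting of $S^3$, so $c\cdot\varphi(c)=\pm1$. Thus $(\gamma,\varphi\gamma)$ and $(c,\varphi c)$ are both bases of $H_1(\Sigma)$. By the Cayley--Hamilton theorem, the map $\psi\in GL_2(\Z)$ taking the first to the second commutes with the action of $\varphi$. It therefore induces a fibre-preserving homeomorphism $h$ of $M_r$ that takes $\gamma$ to $\kappa$.

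Suppose that $\det\psi=-1$, so that $h$ reverses orientation. It takes the meridian of $K$ to that of $K'$, since these are the surface slopes. It takes the longitude of $K$, which is null-homologous in the pattern exterior, to the longitude of $K'$. It also takes the filling slope to the filling slope. Hence $r=-r$, and $\varphi=\tau_a^{\pm1}$. But then $v\cdot\varphi(v)=\pm(v\cdot a)^2$ has the same sign for $v=\gamma$ and $v=c$, which gives $\det\psi=1$.

So $\psi\in SL_2(\Z)$. Lift it to the mapping class group of $\Sigma$ relative to the boundary, which is the braid group $B_3$. Its commutator with $\varphi$ is a power of the boundary twist and has exponent sum zero, so it is trivial. We can therefore choose $h$ to be the identity on $\partial M_r$, and extend it by the identity over $Y$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Constructing thick knots}\label{sec:examples}
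Let $L_n$ be the plat closure of a braid on $2000$ strands with $n-1$ rows of twist regions, where $n$ is even. Writing $s_i$ for the standard generators, the first row is $s_2^3s_4^3\cdots s_{1998}^3$. The remaining rows alternate between $s_1^6s_3^6\cdots s_{1999}^6$ and $s_2^6s_4^6\cdots s_{1998}^6$. Only the first row permutes the strands, and $L_n$ is a knot.

\begin{prop}\label{prop:examples}
The knot $L_n$ is thick for all sufficiently large $n$, and these knots represent infinitely many knot types.
\end{prop}
\begin{proof}
Inserting three half twists does not change the number of Fox $3$-colourings. So $L_n$ has $3^{1000}$ of them, as does the unlink with $1000$ components. Colourings give distinct homomorphisms to the symmetric group $S_3$, all with the same sign character. A group of rank $k$ has at most $3^k$ of these, so the knot group has rank at least $1000$.

All twist coefficients are at least three. By Johnson and Moriah \cite{JM}, the bridge sphere has distance $\lceil n/1996\rceil$. Bachman and Schleimer bound the distance by $2-\chi(S)$, for any essential surface $S$ in the exterior \cite{BaS}. (Their distance is measured in the arc and curve complex, but it is comparable to that of \cite{JM}. Their theorem is applied after meridionally compressing $S$.) So the least value of $-\chi(S)$ tends to infinity with $n$. In particular the exterior is hyperbolic for large $n$, and both assertions follow.
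\end{proof}

The reversed mirror $-L_n$ is also thick, and $L_n\#-L_n$ is slice. Its untwisted Whitehead double is therefore slice, and determines $L_n$ up to mirroring and reversal through its JSJ decomposition. Corollary~\ref{cor:main} now follows from Theorem~\ref{thm:main}.

\appendix
\section{The rank estimate}
We derive Lemma~\ref{lem:rank}, which is a relative form of the rank estimates in \cite{We2}, from Weidmann's Nielsen method \cite{We1}.

Let a group $G$ act on a simplicial tree without inversions. For a non-trivial subgroup $U$ generated by finitely many elliptic elements, let $T_U$ be the smallest $U$-invariant subtree containing every point fixed by a non-trivial element of $U$. Suppose that $G$ is generated by such subgroups $U_1,\dots,U_k$ and a finite set $H$. Weidmann's theorem says that either $G=U_1*\dots*U_k*F(H)$, or we can conjugate the $U_i$ and replace $H$ by a set of the same size so that they still generate $G$ and one of the following holds:
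\begin{enumerate}
\item[(a)] $T_{U_i}\cap T_{U_j}\neq\emptyset$ for some $i\neq j$;
\item[(b)] $T_{U_i}\cap hT_{U_i}\neq\emptyset$ for some $i$ and some $h\in H$;
\item[(c)] some $h\in H$ is elliptic.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Write $G=\pi_1(Y)=A*_PB$, where $A=\pi_1(W)$, $B=\pi_1(M)$ and $P=\pi_1(T)$. This group is torsion-free and freely indecomposable, and $P$ is malnormal in $A$. Let $v$ be the vertex of the Bass--Serre tree stabilized by $B$. If $d(v,gv)\leq2j$, then $g$ is a product of elements of $B$ and at most $j$ elements of $A$, which we call its \emph{letters}.

Let $A_1$ be finitely generated with $P\leq A_1\leq A$, and put $G_1=\langle A_1,B\rangle$. Suppose that $G\neq G_1$ and that $G$ is generated by $G_1$ and $r$ elements. We show that $r$ can be lowered by one after adding three generators to $A_1$. Starting from $A_1=P$, this proves the lemma, since $G_1\cap A=A_1$.

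Apply Weidmann's theorem with $U_1=G_1$. Each of the other generators either lies in $H$ or generates an elliptic cyclic subgroup $U_i$. Choose such a generating system with $|H|$ minimal. Then (c) cannot occur, so (a) or (b) does. After an overall conjugation we still have $U_1=G_1$.

By malnormality, the fixed set of a non-trivial element lies in the star of a translate of $v$. Hence $T_{G_1}$ lies within distance three of the orbit $G_1v$. For elliptic $s\neq1$, the tree $T_{\langle s\rangle}$ lies in the star of a vertex $g_sv$, and $g_s^{-1}sg_s$ has at most one letter. There are four cases.
\begin{itemize}
\item If $T_{G_1}$ meets $hT_{G_1}$, then some element of $G_1hG_1$ has at most three letters. Add them to $A_1$ and discard $h$.
\item If $T_{G_1}$ meets $T_{\langle s\rangle}$, then after conjugating $s$ by an element of $G_1$ we can choose $g_s$ with at most two letters. Add these and the letter of $g_s^{-1}sg_s$ to $A_1$, and discard $s$.
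\item If $T_{\langle s\rangle}$ meets $hT_{\langle s\rangle}$, then $g_s^{-1}hg_s$ has at most one letter. Add it and the letter of $g_s^{-1}sg_s$ to $A_1$, and replace $s,h$ by $g_s$.
\item If $T_{\langle s\rangle}$ meets $T_{\langle u\rangle}$, then $g_s^{-1}g_u$ has at most one letter. Add it and the letters of $g_s^{-1}sg_s$ and $g_u^{-1}ug_u$ to $A_1$, and replace $s,u$ by $g_s$.\qedhere
\end{itemize}
\end{proof}

\end{document}
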